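\documentclass[reqno,a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}

\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Metric dichotomies for graph families]{Metric dichotomies and growth of distortion for trees and minor-closed families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Metric dichotomy, bi-Lipschitz distortion, tree metrics, planar metrics, graph minors}
\subjclass[2020]{46B85, 30L05, 05C83}

\begin{abstract}
{\it A class of finite metric spaces has the dichotomy property if its worst distortion in every host space is either $1$ or $\infty$. We determine all minor-closed families of graphs whose metrics have this property. Apart from a trivial case, these are the paths and the family of all graphs. For trees, every nondecreasing function $1\le s(N)=o(\sqrt N)$ is asymptotic to the worst distortion of $N$-point spaces in some host. This answers a question of Mendel. The same holds, with a smaller power of $N$, for planar graphs, graphs of bounded genus or treewidth, and $K_t$-minor-free graphs.}
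\end{abstract}

\maketitle

\section{Introduction}

Matou\v sek \cite{Mat} proved that if all finite metric spaces embed into a metric space $H$ with bounded distortion, then they all embed into $H$ almost isometrically. The same is true for the finite subsets of the line and for those of $L_p$. Following Arora et al.\ \cite{ALNRRV} and Mendel \cite{Men}, a class with this behaviour is said to have the \emph{dichotomy property}. In the main examples a submultiplicativity argument widens the gap. The worst distortion of $N$-point spaces, unless it is always $1$, is at least a power of $N$ for subsets of the line, and at least a power of $\log N$ for subsets of $L_1$ and for arbitrary metrics \cite{BMW,MN1,Men}.

We consider the shortest path metrics of weighted graphs from a minor-closed family $\F$. Let $D_N(H,\F)$ be the worst distortion in $H$ of such a metric on at most $N$ points. We ask which families have the dichotomy property, and which rates of growth of $D_N(H,\F)$ are possible when it fails.

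The closest earlier work is that of Mendel and Naor \cite{MN2}, who answered a question of Fefferman by showing that trees fail the dichotomy property. Their results concern the distortion $c_H(B_n)$ of the complete binary tree of depth $n$. Suppose that $s(n)\ge4$, that $s(n)$ and $n/s(n)$ are nondecreasing, and that $s(n)=o(\log n/\log\log n)$. They construct a host with $c_H(B_n)\sim s(n)$ along a subsequence \cite[Theorem 1.10]{MN2}. Mendel \cite[Question 5]{Men} asked for an extension to the family $\T$ of all forests, in terms of the number of points. Specifically, given such an $s$ and $\delta>0$, is there a host with
\[
(1-\delta)s(\log N)\le D_N(H,\T)\le s(\log N)
\]
for large $N$?

The answer is positive, in a much wider range. In Theorem \ref{trees} we construct, for \emph{every} nondecreasing $s\ge1$, a host with
\begin{equation}\label{intro}
\Big(\frac1{s(N)}+\frac4{\sqrt N}\Big)^{-1}\le D_N(H,\T)\le s(N),\qquad N\ge1.
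\end{equation}
For binary trees we obtain $c_H(B_n)\sim s(n)$ whenever $s(n)=o(n)$. This determines, up to constants, all possible subexponential rates of growth of $c_H(B_n)$ (Corollary \ref{rates}).

The phenomenon is not confined to trees. Suppose that $\F$ contains all graphs of treewidth at most $j$ and omits some complete bipartite graph $K_{j+1,p}$. By Theorem \ref{growth}, every nondecreasing function $1\le s(N)=o(N^{1/(14j)})$ is then asymptotic to $D_N(H,\F)$ for a suitable $H$. In particular, every number $b\ge1$ is the exact worst distortion of the planar metrics in some host. Finally, Theorem \ref{classification} lists all minor-closed families with the dichotomy property.

For some families, the mere failure of the dichotomy property can also be read off from bounded distortion embeddings into $L_1$, because $K_{2,3}$ does not embed there isometrically. Such embeddings are given in \cite{GNRS} for series-parallel graphs, and in the recent preprints \cite{O1,O2} for planar graphs and graphs of bounded treewidth. They do not produce hosts with slowly divergent distortion.

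On trees, our hosts are assembled from the horizontally contracted metrics of \cite{MN2}. The lower bound there rests on metric differentiation and a classification of approximate forks. We use the pigeonhole principle instead, to find many distant points whose images have almost the same height. In a general graph we then build a forbidden minor, one branch set of which is a ball about the root. This use of the distance from a root goes back at least to Klein, Plotkin and Rao \cite{KPR}.

\section{Definitions and preliminaries}

\subsection{Distortion}
A map $f:X\to H$ between metric spaces is a \emph{$D$-embedding} if, for some $\lambda>0$,
\[
\lambda d_X(x,y)\le d_H(fx,fy)\le D\lambda d_X(x,y),\qquad x,y\in X.
\]
We write $c_H(X)$ for the infimum of all $D\ge1$ for which such a map exists, with $\inf\emptyset=\infty$.

Graphs are finite and simple unless stated otherwise. A \emph{weighted graph} is a connected graph with positive edge lengths. We identify it with its vertex set, equipped with the shortest path metric $d$. When all lengths equal $1$, the graph is \emph{unweighted} and its metric is denoted by $\delta$. Balls are closed and consist of vertices, so every ball induces a connected subgraph.

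For a family $\F$ of graphs, $\X(\F)$ is the class of metric spaces isometric to a set of vertices of a weighted graph from $\F$. Put
\[
D_N(H,\F)=\sup\{c_H(X):X\in\X(\F),\ |X|\le N\},\qquad
D(H,\F)=\sup_N D_N(H,\F).
\]
The family $\F$ has the \emph{dichotomy property} if $D(H,\F)\in\{1,\infty\}$ for every metric space $H$.

\subsection{Minors and treewidth}
A graph has a $K_{j+1,p}$ minor if it contains pairwise disjoint nonempty connected vertex sets $A_0,\dots,A_j,X_1,\dots,X_p$ such that every $X_i$ is adjacent to every $A_k$.

Start from the complete graph $K_j$, and repeatedly add a new vertex joined to all vertices of an existing $j$-clique. The resulting graphs have treewidth at most $j$, and so do their subdivisions.

The following published results are needed only in Theorem \ref{classification}.
\begin{enumerate}
\item[(A)] Let $\X$ be the class of all finite metric spaces, or the class of finite subsets of $\mathbb R$. Then $\sup_{X\in\X}c_H(X)\in\{1,\infty\}$ for every $H$ (\cite{Mat}; see also \cite[Theorem 1]{Men}).
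\item[(B)] The graphs that exclude a fixed forest as a minor have bounded pathwidth \cite{RS}.
\item[(C)] A weighted graph of pathwidth $k$ embeds into $\ell_2$ with distortion $O(\sqrt k)$ \cite{AFGN}.
\end{enumerate}

\section{Metrics $d_\eta$, $0<\eta\le1$}

Let $G$ be a weighted graph with a root $o$. The \emph{height} of a vertex $x$ is $h(x)=d(o,x)$. For $0<\eta\le1$ define the metric
\[
d_\eta(x,y)=\eta\, d(x,y)+(1-\eta)|h(x)-h(y)|.
\]
Since $|h(x)-h(y)|\le d(x,y)$, we have
\begin{equation}\label{basic}
\max\{\eta\, d(x,y),\,|h(x)-h(y)|\}\le d_\eta(x,y)\le d(x,y).
\end{equation}

Let $f$ be a $D$-embedding of an unweighted graph $Q$ into $(G,d_\eta)$. Multiplying the edge lengths of $G$ by a constant, we may assume that $\lambda=1$. We then call $f$ \emph{normalized}. With $\rho=\eta d$, a normalized embedding satisfies
\begin{gather}
\delta(u,v)\le \rho(fu,fv)+|h(fu)-h(fv)|,\label{lower}\\
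\rho(fu,fv)\le D\,\delta(u,v),\qquad |h(fu)-h(fv)|\le D\,\delta(u,v).\label{upper}
\end{gather}

Now fix a family $\F$ and a nondecreasing function $s:\mathbb N\to[1,\infty)$. For each isometry type $X\in\X(\F)$, choose a realization of $X$ in a weighted graph from $\F$, and choose a root. Equip $X$ with the metric $d_\eta$, where $\eta=1/s(|X|)$, and rescale it to have diameter at most $1$. Let $H(\F,s)$ be the disjoint union of these \emph{pieces}, with distance $1$ between points of different pieces.

\begin{lem}\label{host}
The metric space $H=H(\F,s)$ has the following properties.
\begin{enumerate}
\item[(i)] $D_N(H,\F)\le s(N)$ for all $N$.
\item[(ii)] Let $Q$ be an unweighted graph with $N$ vertices which has a $D$-embedding into $H$, where $D<\diam Q$. Then $Q$ has a normalized $D$-embedding into $(G,d_\eta)$, where $G\in\F$ and $\eta=1/s(N')$ for some $N'\ge N$. In particular, $\eta\le1/s(N)$.
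\end{enumerate}
\end{lem}

\begin{proof}
The first assertion follows from \eqref{basic}. In the second, the scaling factor satisfies $\lambda\diam Q\le1$. Adjacent vertices are therefore mapped to points at distance at most $D\lambda<1$. Since $Q$ is connected, its image lies in one piece, and this piece has at least $N$ points.
\end{proof}

\section{Metrics $d_\eta$ on trees}

Let $G$ be a rooted weighted tree, and let $x\wedge y$ denote the last common ancestor of $x$ and $y$. Then
\begin{equation}\label{htree}
d_\eta(x,y)=|h(x)-h(y)|+2\eta\big(\min\{h(x),h(y)\}-h(x\wedge y)\big).
\end{equation}
This is the metric of \cite{MN2} with a constant contraction factor.

\begin{lem}\label{pair}
Let $f$ be a normalized $D$-embedding of an unweighted graph $Q$ into $(G,d_\eta)$, where $G$ is a tree. If $z,w\in Q$ and $\delta(z,w)=2\ell>0$, then
\[
2\ell\le |h(fz)-h(fw)|+D+2\eta D\ell .
\]
\end{lem}

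\begin{proof}
Let $y_0=fz,y_1,\dots,y_{2\ell}=fw$ be the image of a shortest path from $z$ to $w$. Put $a=\min\{h(fz),h(fw)\}$. Each vertex of the path is within distance $\ell$ of one of its ends, so $h(y_i)\ge a-D\ell$ by \eqref{upper}. Since $d_\eta(y_i,y_{i+1})\le D$, formula \eqref{htree} gives
\[
h(y_i\wedge y_{i+1})\ge a-D\ell-\frac D{2\eta}.
\]
In a rooted tree, $h(y_0\wedge y_{2\ell})\ge\min_i h(y_i\wedge y_{i+1})$. Hence
\[
2\eta\big(a-h(fz\wedge fw)\big)\le2\eta D\ell+D.
\]
It remains to substitute this into \eqref{htree} and to use $d_\eta(fz,fw)\ge2\ell$.
\end{proof}

We can now answer Mendel's question.

\begin{thm}\label{trees}
Let $s:\mathbb N\to[1,\infty)$ be nondecreasing.
\begin{enumerate}
\item[(i)] The host $H=H(\T,s)$ satisfies \eqref{intro}. In particular, $D_N(H,\T)\sim s(N)$ if $s(N)=o(\sqrt N)$.
\item[(ii)] There is a host $H$ such that
\[
\Big(\frac1{s(n)}+\frac5n\Big)^{-1}\le c_H(B_n)\le s(n),\qquad n\ge1.
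\]
\end{enumerate}
\end{thm}

\begin{proof}
(i) The upper bound is Lemma \ref{host}(i). The lower bound is trivial for $N<4$, so let $N\ge4$ and put $\ell=\lfloor\sqrt N/2\rfloor\ge\sqrt N/4$. Join $2\ell+1$ paths of length $\ell$ at a common endpoint, and call their other endpoints the tips. This tree has $2\ell^2+\ell+1\le N$ vertices. Attach one more path at the centre to obtain an unweighted tree $Q$ with exactly $N$ vertices.

We claim that every $D$-embedding of $Q$ into $H$ satisfies
\[
\frac1D\le\frac1{s(N)}+\frac1\ell .
\]
This is clear if $D\ge2\ell$. Otherwise Lemma \ref{host}(ii) gives a normalized $D$-embedding $f$ into a tree $(G,d_\eta)$ with $\eta\le1/s(N)$. The heights of the images of the $2\ell+1$ tips lie in an interval of length $2D\ell$. Thus $|h(fz)-h(fw)|\le D$ for two distinct tips $z,w$. Lemma \ref{pair} yields $2\ell\le2D+2\eta D\ell$, which proves the claim.

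(ii) Consider first a normalized $D$-embedding $f$ of $B_n$ into a tree $(G,d_\eta)$. Put $k=\lceil n/2\rceil$ and choose one leaf below each of the $2^k$ vertices of depth $k$. The heights of their images lie in an interval of length $2Dn$. Hence two of these leaves, $z$ and $w$, satisfy
\[
|h(fz)-h(fw)|\le\frac{2Dn}{2^k-1}\le4D.
\]
We have $\delta(z,w)=2\ell$ with $\ell\ge n-k+1\ge n/2$. By Lemma \ref{pair},
\begin{equation}\label{binary}
\frac1D\le\eta+\frac5n.
\end{equation}

Now define $\tilde s(N)=s(n)$ for $|B_n|\le N<|B_{n+1}|$, and $\tilde s(1)=\tilde s(2)=1$. Take $H=H(\T,\tilde s)$. Lemma \ref{host}(i) gives the upper bound. For a $D$-embedding of $B_n$ into $H$, the inequality $1/D\le1/s(n)+5/n$ is trivial if $D\ge2n$. If $D<2n$, it follows from Lemma \ref{host}(ii) and \eqref{binary}.
\end{proof}

\begin{cor}\label{infinite}
For every $b\ge1$, the infinite binary tree carries a metric which is $b$-equivalent to its usual metric and has the following property. If $B_n$ embeds into it with distortion at most $b-\varepsilon$, where $\varepsilon>0$, then $n\le5b^2/\varepsilon$.
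\end{cor}

\begin{proof}
Take $d_{1/b}$. The image of $B_n$ lies in a finite rooted subtree, so \eqref{binary} gives $5/n\ge(b-\varepsilon)^{-1}-b^{-1}\ge\varepsilon/b^2$.
\end{proof}

The corresponding result in \cite[Theorem 1.12]{MN2} requires $b\ge4$ and gives $n\le b^{Cb^2/\varepsilon}$.

Above linear growth there is a genuine gap. This follows from the standard argument for doubling spaces, which we include to show that the range in Theorem \ref{trees}(ii) is the right one.

\begin{prop}\label{gap}
For every metric space $H$, either $c_H(B_n)\le2n$ for all $n$, or there is $\kappa>0$ such that $c_H(B_n)\ge2^{\kappa n}/(2n)$ for all $n$.
\end{prop}

\begin{proof}
We may assume that $|H|\ge2$. For $t\ge1$, let $P(t)$ be the supremum of the cardinalities of finite subsets of $H$ whose diameter is at most $t$ times their least nonzero distance. Then
\[
P(tu)\le P(t)P(2u),\qquad t,u\ge1.
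\]
Indeed, take a set with least distance $a$ and diameter at most $tua$. A maximal $ua$-separated subset has at most $P(t)$ points. The balls of radius $ua$ about these points cover the set, and each contains at most $P(2u)$ of its points. It follows that $P(2^{i+1})\le P(4)^i$ for $i\ge1$.

If $P(4)<\infty$, then a $D$-embedding of $B_n$ gives
\[
2^n\le P(2nD)\le P(4)^{\log_2(2nD)}.
\]
This is the second alternative. If $P(4)=\infty$, divide $[1,4]$ into finitely many short intervals and apply Ramsey's theorem to the rescaled distances. We find arbitrarily large subsets of $H$ which are arbitrarily close to equilateral. Hence $c_H(B_n)\le\diam B_n=2n$.
\end{proof}

Theorem \ref{trees}(ii) and Proposition \ref{gap} together describe the subexponential rates.

\begin{cor}\label{rates}
Let $s\ge1$ be nondecreasing, with $s(n)=2^{o(n)}$. There is a metric space $H$ with $c_H(B_n)\asymp s(n)$ if and only if $s(n)=O(n)$.
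\end{cor}

\section{Metrics $d_\eta$ on graphs with an excluded minor}

Throughout this section $j\ge1$ and $p\ge2$ are fixed integers, and $C$ denotes constants that depend only on them.

Our first estimate uses no subdivided edges, which will allow us to apply it to arbitrary minor-closed families.

\begin{prop}\label{bipartite}
Let $G$ be a rooted weighted graph without a $K_{j+1,p}$ minor. Then the unweighted graph $K_{j,42p}$ has no $1.05$-embedding into $(G,d_{1/2})$.
\end{prop}

\begin{proof}
Suppose that there is such an embedding, and identify the vertices of $K_{j,42p}$ with their images. After rescaling,
\[
\delta(u,v)\le d(u,v)+|h(u)-h(v)|\le1.05\,\delta(u,v).
\]
Let $a_1,\dots,a_j$ be the side of size $j$. The heights of the other $42p$ vertices lie in an interval of length $2.1$. Hence $p$ of them, say $x_1,\dots,x_p$, have heights in an interval $[h_0,h_0+0.05]$.

For $i\ne i'$ we have $d(x_i,x_{i'})\ge1.95$. Also $d(x_i,a_k)\le1.05$ for all $i,k$. Using $p\ge2$, we obtain successively
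\[
d(x_i,a_k)\ge0.9,\qquad |h(x_i)-h(a_k)|\le0.15,\qquad d(a_k,a_{k'})\ge1.7\quad(k\ne k').
\]

Put $\tau=h_0-0.75$ and $A_0=\{v:h(v)<\tau\}$. Let $X_i$ be the $d$-ball about $x_i$ of radius $h(x_i)-\tau\in[0.75,0.8]$. These balls are pairwise disjoint and avoid $A_0$. Every vertex of a shortest path from $x_i$ to $o$ lies in $X_i\cup A_0$. The root cannot belong to all the $X_i$, so $o\in A_0$. Thus $A_0$ is nonempty, connected and adjacent to every $X_i$.

Choose a shortest path $P_{ik}$ from $x_i$ to $a_k$, and put
\[
A_k=\bigcup_{i=1}^p(P_{ik}\setminus X_i),\qquad 1\le k\le j.
\]
Each $P_{ik}\setminus X_i$ is a terminal segment containing $a_k$. Therefore $A_k$ is connected and adjacent to every $X_i$.

It remains to check disjointness. A vertex of $P_{ik}$ is at distance at least $1.95-1.05=0.9$ from $x_{i'}$ when $i'\ne i$. So $A_k$ avoids all the $X_i$. Moreover, $A_k$ lies within distance $0.3$ of $a_k$. Hence $A_1,\dots,A_j$ are pairwise disjoint, and their vertices have height at least $h_0-0.45>\tau$. We have constructed a $K_{j+1,p}$ minor, a contradiction.
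\end{proof}

With larger test graphs we can show that the trivial bound $1/\eta$ in \eqref{basic} is asymptotically optimal. For $n\in\mathbb N$, set
\begin{gather*}
r=5n^2,\qquad \ell=100n^3,\qquad M=2n\ell+1,\qquad \Delta=(j\ell+1)(M+1),\\
m=M\big(j(M+1)+p(2\Delta+1)\big).
\end{gather*}
Start with $K_j$ and perform $j$ rounds. In each round, give every $j$-clique present at the start of the round $m$ new vertices, each joined to exactly the vertices of that clique. Finally, replace every edge by a path of length $\ell$. Denote the resulting unweighted graph by $Q_n$.

The treewidth of $Q_n$ is at most $j$. A round multiplies the number of $j$-cliques by $1+jm$, and $m\le Cn^{11}$. Therefore
\begin{equation}\label{size}
|Q_n|\le C\ell m^j\le Cn^{14j},\qquad \diam Q_n\ge2\ell>n.
\end{equation}

\begin{prop}\label{sharp}
Let $G$ be a rooted weighted graph without a $K_{j+1,p}$ minor, and let $0<\eta\le1$. Every $D$-embedding of $Q_n$ into $(G,d_\eta)$ satisfies
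\[
D\ge\min\Big\{n,\ \Big(1-\frac1n\Big)\frac1\eta\Big\}.
\]
\end{prop}

\begin{proof}
Suppose that $f$ is a normalized $D$-embedding with
\begin{equation}\label{assume}
D\le n,\qquad \eta D\le1-1/n.
\end{equation}
We shall construct a $K_{j+1,p}$ minor of $G$. In this proof all distances and balls in $G$ refer to $\rho=\eta d$. Note that $\eta h$ is $1$-Lipschitz for this metric.

\emph{Step 1: a clique with separated images.}
Consider the $m$ vertices given to a $j$-clique $K$ in one round. Their mutual distances in $Q_n$ equal $2\ell$. By \eqref{upper}, the heights of their images lie in an interval of length $2n\ell$. If two of the images lie in a ball of radius $\ell/4$, then their heights differ by at least $\ell$, by \eqref{lower}. Such a ball therefore contains at most $2n+1$ images. Since $m>j(2n+1)$, one of the $m$ vertices has its image at distance more than $\ell/4$ from $f(K)$.

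Apply this in each of the first $j-1$ rounds, starting from the initial clique. Each time, replace one of the remaining initial vertices of the current clique by the vertex just found. We obtain a clique $\{a_1,\dots,a_j\}$, present at the start of the last round, with
\begin{equation}\label{separated}
\rho(fa_k,fa_{k'})>\ell/4=25n^3,\qquad k\ne k'.
\end{equation}

\emph{Step 2: a counting estimate.}
Let $x_1,\dots,x_m$ be the vertices given to this clique in the last round. Let $L_{ik}$ be the path that replaces the edge $x_ia_k$, and put $S_i=\bigcup_kL_{ik}$. Then $|S_i|=j\ell+1$. For $u\in L_{ik}$, let $t(u)$ be the distance from $u$ to $a_k$ along $L_{ik}$. A path can leave $S_i$ only through one of the $a_k$, so
\[
\delta(u,u')\ge t(u)+t(u'),\qquad u\in S_i,\ u'\in S_{i'},\ i\ne i'.
\]
We claim that, for every $z\in G$ and $R\ge1$,
\begin{equation}\label{count}
\#\{i:\ \text{some }u\in S_i\text{ has }t(u)\ge2R\text{ and }\rho(fu,z)\le R\}\le M.
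\end{equation}
Choose one such vertex for each index counted. By \eqref{lower}, the heights of their images differ pairwise by at least $4R-2R\ge2$. All these vertices are within distance $2\ell$ of $a_1$, so the heights lie in an interval of length $4n\ell$. This proves \eqref{count}.

\emph{Step 3: the sets $A_0,\dots,A_j$.}
The numbers $h(fx_i)$ lie in an interval of length $2n\ell$. Hence there are a number $h_0$ and a set $I$ of at least $m/M$ indices such that
\[
h_0\le h(fx_i)\le h_0+1,\qquad i\in I.
\]
By \eqref{lower},
\begin{equation}\label{far}
\rho(fx_i,fx_{i'})\ge2\ell-1,\qquad i,i'\in I,\ i\ne i'.
\end{equation}
For $1\le k\le j$, let $A_k$ be the ball of radius $r$ about $fa_k$. These balls are pairwise disjoint by \eqref{separated}. Put
\[
A_0=\{v\in G:\ \eta h(v)<\eta h_0-\eta D\ell-r\}.
\]
If $i\in I$ and $u\in S_i$, then $h(fu)\ge h_0-D\ell$ by \eqref{upper}. Consequently,
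\begin{equation}\label{avoid}
\text{no vertex within distance $r$ of $f(S_i)$, $i\in I$, belongs to $A_0$.}
\end{equation}
In particular, $A_0$ is disjoint from $A_1,\dots,A_j$.

For $i\in I$, fix a shortest path from $fx_i$ to $o$. Let $V_i$ be the set of its vertices outside $A_0$. This is an initial segment of the path, and it contains $fx_i$. For $v\in V_i$, assumption \eqref{assume} and the equality $\ell/n=20r$ give
\[
\rho(v,fx_i)=\eta h(fx_i)-\eta h(v)\le1+\eta D\ell+r\le\ell-19r+1.
\]
By \eqref{far}, distinct sets $V_i$ are at distance at least $38r-3>2r$. Thus
\begin{equation}\label{vertical}
\text{every ball of radius $r$ meets $V_i$ for at most one $i\in I$.}
\end{equation}
As $|I|\ge2$, it follows that $o\in A_0$. So $A_0$ is nonempty, connected and adjacent to every $V_i$.

\emph{Step 4: the sets $X_i$.}
Join the images of consecutive vertices of $L_{ik}$ by shortest paths in $G$. This gives a walk $W_{ik}$ from $fx_i$ to $fa_k$. Each of its vertices is within distance $n$ of $f(L_{ik})$.

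Discard an index $i\in I$ if $V_i$ meets one of $A_1,\dots,A_j$. By \eqref{vertical}, this removes at most $j$ indices.

Discard $i$ also if $W_{ik}$ meets $A_{k'}$ for some distinct $k,k'\in\{1,\dots,j\}$. In that case some $u\in L_{ik}$ satisfies $\rho(fu,fa_{k'})\le r+n\le6n^2$. By \eqref{upper} and \eqref{separated},
\[
n\,t(u)\ge\rho(fu,fa_k)\ge25n^3-6n^2,
\]
so $t(u)\ge12n^2$. Apply \eqref{count} with $R=6n^2$ and $z=fa_{k'}$, for each $k'$. We see that at most $jM$ indices are removed in this way. The set $I'$ of remaining indices therefore satisfies
\begin{equation}\label{remaining}
|I'|\ge m/M-j(M+1)=p(2\Delta+1).
\end{equation}

For $i\in I'$, let $W'_{ik}$ be the set of vertices visited by $W_{ik}$ before it first enters $A_k$. This set contains $fx_i$, because $V_i$ avoids $A_k$. Define
\[
W'_i=\bigcup_{k=1}^jW'_{ik},\qquad X_i=V_i\cup W'_i.
\]
Then $X_i$ is connected and adjacent to each of $A_0,\dots,A_j$. It is disjoint from all of them, by \eqref{avoid} and the choice of $I'$.

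\emph{Step 5: selecting disjoint sets.}
Let $v\in W'_{ik}$, and choose $u\in L_{ik}$ with $\rho(v,fu)\le n$. Since $v\notin A_k$,
\[
n\,t(u)\ge\rho(fu,fa_k)>r-n\ge4n^2.
\]
It follows that, if $W'_i$ meets $W'_{i'}$, then there are $u\in S_i$ and $u'\in S_{i'}$ with $t(u')\ge4n$ and $\rho(fu,fu')\le2n$. Fix $i$, and apply \eqref{count} with $R=2n$ and $z=fu$ for each $u\in S_i$. This shows that $W'_i$ meets $W'_{i'}$ for at most $(j\ell+1)M$ indices $i'$.

The set $W'_i$ is covered by $j\ell+1$ balls of radius $n\le r$. By \eqref{vertical}, it meets $V_{i'}$ for at most $j\ell+1$ indices $i'$. The sets $V_i$ themselves are pairwise disjoint.

Join distinct $i,i'\in I'$ by an edge when $X_i\cap X_{i'}\ne\emptyset$. The preceding estimates show that this graph has at most $\Delta|I'|$ edges, so its average degree is at most $2\Delta$. By Tur\'an's theorem and \eqref{remaining}, it has an independent set of size $p$. The corresponding sets $X_i$, together with $A_0,\dots,A_j$, form a $K_{j+1,p}$ minor. This contradiction completes the proof.
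\end{proof}

\section{Applications to the dichotomy property}

We first extend Theorem \ref{trees}(i) to larger families.

\begin{thm}\label{growth}
Let $\F$ be a minor-closed family which contains all graphs of treewidth at most $j$ and does not contain $K_{j+1,p}$, where $j\ge1$ and $p\ge2$. Let $s:\mathbb N\to[1,\infty)$ be nondecreasing, with $s(N)=o(N^{1/(14j)})$. Then $H=H(\F,s)$ satisfies
\[
\big(1-CN^{-1/(14j)}\big)s(N)\le D_N(H,\F)\le s(N)
\]
for all sufficiently large $N$, where $C$ depends only on $j$ and $p$. In particular, for every $b\in[1,\infty)$ there is a host with $D(H,\F)=b$.
\end{thm}

\begin{proof}
The upper bound is Lemma \ref{host}(i). By \eqref{size}, for large $N$ we can choose $n\ge C^{-1}N^{1/(14j)}$ with $|Q_n|\le N$. Then $s(N)<n$, provided $N$ is large enough. Attach a path to one vertex of $Q_n$ to obtain an unweighted graph $Q$ with exactly $N$ vertices. This graph belongs to $\F$ and contains $Q_n$ isometrically.

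Suppose that $Q$ has a $D$-embedding into $H$ with $D<(1-1/n)s(N)$. Then $D<n<\diam Q$. By Lemma \ref{host}(ii), $Q_n$ has a $D$-embedding into some $(G,d_\eta)$ with $G\in\F$ and $1/\eta\ge s(N)$. This contradicts Proposition \ref{sharp}. For the last assertion, take $s\equiv b$.
\end{proof}

Next we treat arbitrary minor-closed families. Only the connected members of $\F$ affect $\X(\F)$.

\begin{thm}\label{classification}
A minor-closed family $\F$ containing $K_2$ has the dichotomy property if and only if one of the following holds.
\begin{enumerate}
\item[(i)] $\F$ is the family of all graphs.
\item[(ii)] The connected members of $\F$ are exactly all the paths.
\item[(iii)] The connected members of $\F$ are exactly $K_1$ and $K_2$.
\end{enumerate}
\end{thm}

\begin{proof}
In cases (i) and (ii) the dichotomy property is statement (A). In case (iii), $D(H,\F)=1$ if $H$ has at least two points, and $D(H,\F)=\infty$ otherwise. Assume now that none of (i)--(iii) holds. We exhibit a host with $1<D(H,\F)<\infty$.

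Suppose first that $\F$ contains all stars $K_{1,q}$. Every graph is a minor of a complete bipartite graph, and (i) fails. Hence there is a largest $j\ge1$ such that $K_{j,q}\in\F$ for all $q$. Choose $p\ge2$ with $K_{j+1,p}\notin\F$, and let $H=H(\F,s)$ with $s\equiv2$. The graph $K_{j,42p}$ belongs to $\F$ and has diameter $2$. Lemma \ref{host} and Proposition \ref{bipartite} give
\[
1.05\le D(H,\F)\le2.
\]

Suppose next that $\F$ omits some star. Then $D(\ell_2,\F)<\infty$ by (B) and (C). If $\F$ contains $K_{1,3}$ or the four-cycle $C_4$, we may take $H=\ell_2$. Indeed, the Hilbert space inequalities
\begin{gather*}
\sum_{1\le i<k\le3}\|y_i-y_k\|^2\le3\sum_{i=1}^3\|y_i-y_0\|^2,\\
\|y_1-y_3\|^2+\|y_2-y_4\|^2\le\sum_{i=1}^4\|y_i-y_{i+1}\|^2\qquad(y_5=y_1)
\end{gather*}
show that $c_{\ell_2}(K_{1,3})\ge2/\sqrt3$ and $c_{\ell_2}(C_4)\ge\sqrt2$.

If $\F$ contains neither graph, each of its connected members is a path or a triangle. If $K_3\in\F$, take $H=\mathbb R$. Every three-point space embeds into the line with distortion at most $2$, by laying its two shortest sides end to end. The equilateral triangle requires distortion $2$. Thus $D(\mathbb R,\F)=2$.

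In the remaining case, the connected members of $\F$ are the paths with at most $k$ edges, for some $2\le k<\infty$. Take $H=(\mathbb R,|x-y|^{1/2})$. Map a path with edge lengths $g_i$ to points of the line with consecutive gaps $g_i^2$. By the Cauchy--Schwarz inequality, this is a $\sqrt k$-embedding into $H$. On the other hand, $d_H^2$ satisfies the triangle inequality, so $c_H(\{0,1,2\})\ge\sqrt2$. Hence $\sqrt2\le D(H,\F)\le\sqrt k$.
\end{proof}

\section{Concluding remarks and examples}

\begin{ex}
Theorem \ref{growth} applies to the following families:
\begin{enumerate}
\item[(a)] outerplanar graphs, with $j=1$;
\item[(b)] planar graphs, and graphs embeddable in any fixed compact surface, with $j=2$;
\item[(c)] graphs of treewidth at most $j$, for each $j\ge1$;
\item[(d)] graphs without a $K_t$ minor, for each $t\ge3$, with $j=t-2$.
\end{enumerate}
Thus each of these families has a host with $D_N(H,\F)\sim\log\log\log N$, and another with $D_N(H,\F)\sim e^{\sqrt{\log N}}$.
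\end{ex}

\begin{proof}
Forests are outerplanar and $K_{2,3}$ is not. Graphs of treewidth at most $2$ are planar, while Euler's formula excludes $K_{3,p}$ from a fixed surface for large $p$. Finally, contracting a matching of size $j$ in $K_{j+1,j+1}$ produces $K_{j+2}$, which has treewidth $j+1$. This gives (c) and (d).
\end{proof}

Matou\v sek's bounded distortion Ramsey property implies the dichotomy property (see \cite[Proposition 1]{Men}). It therefore fails for every minor-closed family containing $K_2$ that is not listed in Theorem \ref{classification}.

Two questions are left open. We have not tried to optimize the exponent $1/(14j)$, and we do not know its best value. We also do not know whether $D(H,\F)$ takes every value in $[1,\infty)$ for each minor-closed family that fails the dichotomy property. Theorem \ref{growth} proves this only under its hypothesis on $\F$.

\end{document}
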